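\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\SWF}{\operatorname{SWF}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ttimes}{\mathbin{\widetilde{\times}}}

\title[Critical points and smooth structures]{The minimal number of critical points depends on the smooth structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lusternik--Schnirelmann theorem bounds the number of critical points of a smooth function on a closed manifold from below by a homotopy invariant. We show that the least possible number of critical points is not even a topological invariant. The 4-manifold $(S^1\ttimes S^3)\#(S^2\times S^2)$ carries a smooth function with three critical points, but it has an exotic smooth structure for which every smooth function has at least four. No tameness of the critical points is assumed. The proof uses Haken's finiteness theorem to control a possibly wild critical level, and $\mathrm{Pin}(2)$-equivariant Seiberg--Witten Floer theory to obtain a contradiction.
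\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a closed connected smooth manifold $M$, let $\Crit(M)$ be the least number of critical points of a $C^\infty$ function $M\to\R$, where degenerate critical points are allowed. Determining this number is one of the oldest problems of critical point theory. The classical estimates are
\[
\cat(M)+1\;\leq\;\Crit(M)\;\leq\;\dim M+1,
\]
where $\cat(M)$ is the Lusternik--Schnirelmann category. The lower bound is due to Lusternik and Schnirelmann, and the upper bound to Takens (\cite{T}; see also \cite{CLOT}).

Neither bound sees the smooth structure, and neither do the classical computations. Takens \cite{T} showed that the lower bound is attained for many simply connected manifolds of high dimension, and every homotopy sphere of dimension other than four has $\Crit=2$. The corresponding number for Morse functions on a simply connected manifold of dimension at least six is determined by the homology, by Smale's theorem \cite{Sm}. More recently Sadykov and Trunov \cite{ST2} described the minimum in dimensions at least six in terms of decompositions into balls, for functions whose critical points satisfy a tameness condition.

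\subsection{Dependence on the smooth structure}
Whether $\Crit$ is a homotopy invariant is listed as an open question by Kundu and Rudyak \cite{KR}. We consider the weaker property of topological invariance.

\begin{problem}\label{intro:prob}
Do homeomorphic closed smooth manifolds always have the same value of $\Crit$?
\end{problem}

We answer this problem negatively. Let $S^1\ttimes S^3$ denote the nonorientable $S^3$-bundle over $S^1$, and put
\[
X_0=(S^1\ttimes S^3)\#(S^2\times S^2).
\]

\begin{theorem}\label{intro:thm:main}
There exists a closed smooth 4-manifold $X_1$ homeomorphic to $X_0$ such that
\[
\Crit(X_0)=3\quad\text{and}\quad \Crit(X_1)\geq 4.
\]
\end{theorem}

\begin{corollary}
The number $\Crit$ is not a topological invariant of closed smooth 4-manifolds. In particular it is not a homotopy invariant.
\end{corollary}

Exotic smooth structures on $X_0$ are not new. They were found by Akbulut (\cite{A1}, \cite{A2}) and by Fintushel and Stern \cite{FS}, and are detected by an invariant of Cappell and Shaneson \cite{CS}; see \cite{KPR} for a survey. Our $X_1$ comes from a version of their constructions. The new part of the theorem is the lower bound. We do not decide whether $\Crit(X_1)$ is four or five, and our method does not give an orientable example.

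\subsection{An obstruction to functions with three critical points}
The lower bound is a special case of a general obstruction. By a \textit{cross-section} of a closed connected smooth 4-manifold we mean a smoothly embedded non-separating integral homology 3-sphere.

\begin{theorem}\label{intro:thm:obstruction}
Let $X$ be a closed connected nonorientable smooth 4-manifold with $H_1(X;\Z)\cong\Z$, $H_2(X;\Z)\cong\Z^2$ and $w_2(X)=0$. If $X$ has a cross-section of Rokhlin invariant one, then every smooth function on $X$ has at least four critical points.
\end{theorem}

The difficulty is that an isolated critical point of a $C^\infty$ function can be very complicated. Its level set need not be a cone, and its stable and unstable sets may meet nearby levels in wild compacta. Sadykov and Trunov \cite{ST1} conjectured that such a point always has a ball neighborhood adapted to the gradient flow, and proved this under tameness hypotheses. We assume nothing of this kind.

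Here is an outline of the proof. Suppose that a function on $X$ has three critical points. The middle critical level, with the critical point removed, is an open subset of $S^3$ with three ends and first Betti number two. Hence one end carries no first homology. For a cone-like critical point this end would be a collar of a 2-sphere, and would lead to a non-separating 3-sphere in $X$. In general the end need not contain a separating sphere. We use Haken's finiteness theorem to find a substitute in a nearby regular level, which is allowed to cross the wild set. It gives a 3-ball in $X$ whose boundary lies in a small 4-ball about the critical point. A double branched cover then shows that a certain map on Floer homology has rank at most one. It follows that Manolescu's invariants $\alpha,\beta,\gamma$ coincide for some cross-section, and this is incompatible with Rokhlin invariant one.

\section{Pinched cobordisms and Floer spectra}\label{sec:prelim}

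In this section we fix conventions, introduce pinched homology cobordisms, and state the results from Floer theory that we use. Manifolds and embeddings are smooth unless stated otherwise, and corners are rounded. Homology has integer coefficients unless stated otherwise, and $\F=\Z/2$. A homology sphere is an oriented integral homology 3-sphere, and $\mu$ denotes its Rokhlin invariant. A cross-section $Y$ is two-sided, since $H^1(Y;\F)=0$.

\begin{definition}\label{def:pinched}
A homology cobordism $V$ between homology spheres is called \textit{pinched} if there exist a 4-ball $B\subset\Int V$, a 3-ball $D\subset \Int V$ and a properly embedded arc $\delta\subset V$ with the following properties.
\begin{itemize}
\item The 2-sphere $\partial D$ lies in $\Int B$.
\item The arc $\delta$ joins the two components of $\partial V$, is disjoint from $B$, and meets $D$ transversally in exactly one point.
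\end{itemize}
\end{definition}

The interior of $D$ may meet $B$ in an arbitrary way, and $\partial D$ may be knotted in $B$.

Put $G=\mathrm{Pin}(2)$, let $\widetilde{\R}$ be its sign representation, and write
\[
\mathcal{R}=H^*(BG;\F)=\F[q,v]/(q^3),\qquad \deg q=1,\quad \deg v=4.
\]
Manolescu (\cite{M1}, \cite{M4}) associates to a homology sphere $Y$ a $G$-spectrum $\SWF(Y)$, which is a formal desuspension of a finite pointed $G$-complex. Its $S^1$-fixed set is a sphere up to homotopy. Restriction to this sphere identifies the localized Borel cohomology $v^{-1}\widetilde H^*_G(\SWF(Y);\F)$ with the free $v^{-1}\mathcal{R}$-module generated by the Thom class $e$. Let $\mathcal{I}(Y)$ be the image of $\widetilde H^*_G(\SWF(Y);\F)$ in this localization. Manolescu's invariants are defined by requiring that
\[
2\alpha(Y),\qquad 2\beta(Y)+1,\qquad 2\gamma(Y)+2
\]
be the least degrees of the elements of $\mathcal{I}(Y)$ of the forms $v^ke$, $qv^ke$, $q^2v^ke$ $(k\in\Z)$, respectively.

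\begin{theorem}[Manolescu \cite{M3}, \cite{M4}]\label{thm:Pin2}
$(1)$ For every homology sphere $Y$,
\[
\alpha(-Y)=-\gamma(Y),\qquad \beta(-Y)=-\beta(Y),\qquad \beta(Y)\equiv\mu(Y)\pmod 2.
\]
$(2)$ A connected spin cobordism $W$ from a homology sphere $Y$ to a homology sphere $Y'$ with $b_1(W)=\sigma(W)=0$ induces a stable $G$-map
\[
\Psi_W\colon \SWF(Y)\to\Sigma^{b_2^+(W)\widetilde{\R}}\,\SWF(Y').
\]
On the $S^1$-fixed sets, this map is induced by a linear injection with cokernel $\widetilde{\R}^{b_2^+(W)}$.
\end{theorem}

We also need cobordisms with disconnected ends, but only non-equivariantly. Put
\[
\mathcal{H}(Y)=\widetilde H_*(\SWF(Y);\F).
\]
This vector space is finite dimensional. The spectrum of a disjoint union is the smash product, so $\mathcal{H}(Y\sqcup Y')=\mathcal{H}(Y)\otimes\mathcal{H}(Y')$ and $\mathcal{H}(\emptyset)=\F$.

\begin{theorem}[\cite{M1}, \cite{M2}, \cite{KLS}]\label{thm:sum}
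Let $W$ and $W'$ be connected oriented cobordisms with $H_1=H_2=0$ whose ends are $($possibly empty$)$ disjoint unions of homology spheres. The relative Bauer--Furuta invariant of $W\colon Y\to Y'$ induces a linear map $W_*\colon\mathcal{H}(Y)\to\mathcal{H}(Y')$ which depends only on the diffeomorphism type of $W$ relative to the boundary. The interior connected sum satisfies
\[
(W\# W')_*=W_*\otimes W'_*.
\]
If $Y$ and $Y'$ are connected, then $W_*$ is induced by $\Psi_W$.
\end{theorem}

The connected sum formula is the case of gluing along $S^3$ in \cite[Theorem~1.5]{KLS}, where disconnected ends are allowed.

\section{Three critical points and pinched cobordisms}\label{sec:pinch}

In this section we prove the following theorem. It uses neither gauge theory nor nonorientability.

\begin{theorem}\label{thm:pinch}
Let $X$ be a closed connected 4-manifold with $H_1(X)\cong\Z$ and $H_2(X)\cong\Z^2$. Then $\Crit(X)\geq3$. If equality holds, then $X$ contains a pinched homology cobordism whose boundary components are cross-sections of $X$.
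\end{theorem}

\subsection{Finding a 2-sphere}
The proof rests on the following three-dimensional result. Applying Haken's theorem to nested neighborhoods of a wild compactum is a method of McMillan \cite{Mc}.

\begin{proposition}\label{prop:Haken}
Let $P\subset S^3$ be a compact connected codimension zero submanifold with exactly two boundary components. Suppose that $\Int P$ contains infinitely many pairwise disjoint closed connected surfaces $T_1,T_2,\dots$ satisfying the following conditions.
\begin{itemize}
\item Each $T_n$ separates the two components of $\partial P$.
\item For $m\neq n$, every 1-cycle in $T_m$ has linking number zero with every 1-cycle in $T_n$.
\end{itemize}
Then some 2-sphere in $\Int P$ separates the two components of $\partial P$.
\end{proposition}

\begin{proof}
Suppose that there is no such sphere. By Alexander's theorem, every 2-sphere in $\Int P$ then bounds a ball in $S^3$ that misses $\partial P$ and hence lies in $P$. Thus $P$ is irreducible. The Kneser--Haken finiteness theorem (see \cite[Chapter~III]{J}) gives an integer $N$ such that, among any $N$ disjoint closed connected incompressible surfaces of positive genus in $P$, two cobound a product.

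Compress the surface $T_1\cup\dots\cup T_N$ in $P$ as long as possible, along disks whose interiors miss the whole surface. This process terminates, since each step decreases the sum of the squares of the genera of the components. Before each step, isotope the boundary of the compressing disk off the disks inserted at earlier steps. Let $T_n'$ be the surface obtained from $T_n$. Then $T_n'$ is homologous to $T_n$, and the complement of finitely many disjoint disks in $T_n'$ is contained in $T_n$. By the usual innermost circle argument, every component of $T'_n$ of positive genus is incompressible in $P$.

An arc in $P$ joining the two boundary components has odd intersection number with $T_n'$. Hence some component $\Theta_n$ of $T_n'$ separates them. By our assumption $\Theta_n$ has positive genus. So there are $m\neq n$ such that $\Theta_m$ and $\Theta_n$ cobound a product. Take curves $a,b\subset\Theta_m$ with $a\cdot b=1$, and let $a',b'\subset\Theta_n$ be their parallel copies. Then
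\[
\lk(a,b')-\lk(a',b)=\pm1.
\]
We can isotope $a,b$ within $\Theta_m$, and $a',b'$ within $\Theta_n$, off the inserted disks. This does not change the two linking numbers, and it moves the curves into $T_m$ and $T_n$. Both linking numbers therefore vanish, a contradiction.
\end{proof}

\subsection{The critical level}
Let $X$ be as in Theorem~\ref{thm:pinch}, and let $f\colon X\to\R$ be a smooth function with at most three critical points. Fix a Riemannian metric. Since the critical set is finite, every gradient trajectory converges to a critical point in each time direction.

Let $m_-$ and $m_+$ be a minimum point and a maximum point, and let $O_\pm$ be the set of points whose trajectories converge to $m_\pm$ as $t\to\pm\infty$. These sets are open, as $m_\pm$ are strict local extrema. They are contractible, because the flow carries any compact subset of $O_\pm$ into a small ball about $m_\pm$.

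If there were no other critical point, then $X-\{m_+\}=O_-$ would be contractible. So there is a third critical point $p$, and this proves $\Crit(X)\geq 3$. If $f(p)=f(m_-)$, then the connected set $X-\{m_+\}$ is the disjoint union of the open basins of $m_-$ and $p$, which is impossible. Likewise $f(p)\neq f(m_+)$. Composing $f$ with a diffeomorphism of $\R$, we may assume that $f(m_\pm)=\pm3$ and $f(p)=0$. Put
\[
Z_\pm=f^{-1}(\pm1),\qquad Z_0=f^{-1}(0),\qquad E=Z_0-\{p\}.
\]
Every nonconstant trajectory begins at $m_-$ or ends at $m_+$, and it does both exactly when it meets $E$. Hence
\begin{equation}\label{eq:cover}
X-\{p\}=O_-\cup O_+,\qquad O_-\cap O_+\cong E\times\R.
\end{equation}

\begin{lemma}\label{lem:level}
$(1)$ The levels $Z_\pm$ are 3-spheres, and the sets $\{f\geq2\}$ and $\{f\leq-2\}$ are contractible.\\
$(2)$ The open 3-manifold $E$ has two components, $H_1(E)\cong\Z^2$, and $H_2(E)\cong\Z$.
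\end{lemma}

\begin{proof}
(1) The manifold $O_\pm-\{m_\pm\}\cong Z_\pm\times\R$ is connected and simply connected, so $Z_\pm\cong S^3$ by Perelman's theorem (see \cite{MT}). The set $\{\pm f\geq 2\}$ is a deformation retract of $O_\pm$.

(2) By \eqref{eq:cover}, we have $\widetilde H_k(E)\cong H_{k+1}(X-\{p\})$. This gives the first two claims. The mod 2 Betti numbers of $X$ are $1,1,2,1,1$. So $X-\{p\}$ has Euler characteristic one, and $H_3(X-\{p\})$ is finitely generated of rank one. It is torsion-free, being the second homology of an open 3-manifold.
\end{proof}

Name the components $E_1$ and $E_2$ so that $H_2(E_1)=0$ and $H_2(E_2)\cong\Z$. By the second deformation lemma (\cite[Chapter~I, Section~3]{Ch}) applied to $f$ and $-f$, moving along the closures of trajectories defines a deformation retraction
\[
r\colon f^{-1}([-1,1])\to Z_0.
\]
It maps $Z_\pm-r^{-1}(p)$ diffeomorphically onto $E$. In this way we regard $E$ as an open subset of each of the spheres $Z_-$ and $Z_+$.

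\begin{definition}
A compact codimension zero submanifold $C\subset E$ is a \textit{core} if $H_k(C)\to H_k(E)$ is bijective for $k=0$ and surjective for $k=1,2$, and no component of $E-\Int C$ is compact.
\end{definition}

Every compact subset of $E$ lies in the interior of a core: enlarge it to a submanifold satisfying the homological conditions, and add the compact complementary components. A core satisfies
\begin{equation}\label{eq:core}
H_0(E,C)=H_1(E,C)=H_3(E,C)=0.
\end{equation}
In particular $H_2(C)\cong H_2(E)$. Put $C_j=C\cap E_j$. A compact connected codimension zero proper submanifold of $S^3$ has $1+b_2$ boundary components. We can therefore write
\[
\partial C_1=F_1,\qquad \partial C_2=F_2\sqcup F_3
\]
with each $F_i$ connected. For $F_i\subset\partial C_j$, let $R_i^\pm$ be the component of $Z_\pm-\Int C_j$ bounded by $F_i$, and put $N_i=R_i^\pm\cap E_j$. Since $E_j$ is connected, $N_1,N_2,N_3$ are exactly the components of $E-\Int C$.

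In $Z_\pm$, the set $C_1$ lies in one of $R_2^\pm$ and $R_3^\pm$. Let $L^\pm$ denote the other one. Then
\[
Z_\pm-\Int C=L^\pm\sqcup P^\pm,
\]
where $P^\pm$ is connected and has two boundary components, one of which is $F_1$. Finally, put
\[
U=r^{-1}(Z_0-\Int C).
\]
This is the compact 4-manifold obtained from $f^{-1}([-1,1])$ by removing the product $\Int C\times[-1,1]$. It contains $p$ in its interior.

\begin{lemma}\label{lem:U}
The manifold $U$ is connected and orientable, $H_2(U)=H_3(U)=0$, and $H_1(\partial U)\to H_1(U)$ is an isomorphism of free abelian groups. Moreover $\partial L^-\neq\partial L^+$.
\end{lemma}

\begin{proof}
The manifold $U$ deformation retracts onto $Z_0-\Int C$, which is the one-point compactification of $E-\Int C$. Using \v{C}ech cohomology and Poincar\'e--Lefschetz duality, we obtain
\[
\widetilde H^k(U)\cong H^k_c(E-\Int C)\cong H_{3-k}(E,C).
\]
By \eqref{eq:core}, $U$ is connected and $H^k(U)=0$ for $k\geq2$. Thus $H_1(U)$ is free and $H_2(U)=H_3(U)=0$.

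Duality modulo 2 gives $H_1(U,\partial U;\F)=0$, so $\partial U$ is connected. Up to diffeomorphism, $\partial U$ is the union of $L^-\sqcup P^-$ and $L^+\sqcup P^+$ along $\partial C$. It follows that $\partial L^-\neq\partial L^+$, and that these four orientable pieces are glued in a chain along connected surfaces. Hence $\partial U$ is orientable. Since $H_1(\partial U;\F)\to H_1(U;\F)$ is onto, $U$ is orientable too. Integral duality now gives $H_1(U,\partial U)=H_2(U,\partial U)=0$, which proves the remaining claim.
\end{proof}

Choose cores $C^1\subset C^2\subset\cdots$ exhausting $E$, each contained in the interior of the next. We write $F_i(n)$, $R_i^\pm(n)$, $U(n)$ and so on for the objects associated with $C^n$. Each of the three noncompact sets $N_i(n)$ contains at least one, and hence exactly one, of the three components of $E-\Int C^{n+1}$. We may thus choose the labels so that $N_i(n+1)\subset N_i(n)$, and then $R_i^\pm(n+1)\subset R_i^\pm(n)$. By Lemma~\ref{lem:U}, we may also assume that $L^-=R_2^-$ and $L^+=R_3^+$ for $n=1$, and consequently for all $n$. With these labels,
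\begin{equation}\label{eq:chain}
\partial U\cong L^-\cup_{F_2}P^+\cup_{F_1}P^-\cup_{F_3}L^+ .
\end{equation}
Replacing $f$ by $-f$ exchanges the two signs and the labels $2$ and $3$.

\begin{lemma}\label{lem:end}
After passing to a subsequence of the cores, there exists $i\in\{1,2,3\}$ such that, for every $n$, each 1-cycle in $F_i(n)$ bounds in $\Int C^{n+1}$.
\end{lemma}

\begin{proof}
Put $A_i=\bigcap_nR_i^-(n)$. Then $E_1=Z_--A_1$ and $E_2=Z_--(A_2\sqcup A_3)$. By the Mayer--Vietoris sequence, the inclusions induce an isomorphism
\begin{equation}\label{eq:split}
H_1(E_2)\cong H_1(Z_--A_2)\oplus H_1(Z_--A_3).
\end{equation}
Thus $H_1(E)\cong\Z^2$ is the direct sum of the three groups $H_1(Z_--A_i)$, and one of them vanishes. Fix such an $i$. We claim that $H_1(F_i(n))\to H_1(E)$ is zero for all large $n$.

This is clear if $i=1$. Suppose that $i=2$; the case $i=3$ is the same. By Alexander duality $\varinjlim H^1(R_2^-(n))=0$, so $H^1(R_2^-(1))\to H^1(R_2^-(n))$ is zero for large $n$. The first homology of a compact submanifold of $S^3$ is free. Hence $H_1(R_2^-(n))\to H_1(R_2^-(1))$ is zero for such $n$. Every 1-cycle in $F_2(n)$ then bounds in $R_2^-(1)$, which is disjoint from $A_3$. So its class vanishes in both summands of \eqref{eq:split}, proving the claim.

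Since each $H_1(F_i(n))$ is finitely generated, the required subsequence exists.
\end{proof}

\subsection{Construction of the cobordism}

\begin{proof}[Proof of Theorem~\ref{thm:pinch}]
We use the cores and the index $i$ of Lemma~\ref{lem:end}. Replacing $f$ by $-f$ if necessary, we may assume $i\in\{1,2\}$, so that $F_i(n)\subset\partial P^+(n)$. Symbols without an index $n$ will refer to the core $C=C^1$.

\smallskip
\textit{Step 1: a sphere near $p$.}
Take a 4-ball $B\subset\Int U$ with $p\in\Int B$. The compact sets $U(k)\cap f^{-1}([0,\varepsilon])$ decrease to $\{p\}$ as $k\to\infty$ and $\varepsilon\to0$. Fix $k$ and $0<\varepsilon<1$ such that
\begin{equation}\label{eq:small}
U(k)\cap f^{-1}([0,\varepsilon])\subset\Int B.
\end{equation}
For $n>k$, the surface $F_i(n)$ lies in $\Int P^+(k)$, and it cobounds $C^n\cap N_i(k)$ with the boundary component $F_i(k)$. So it separates the two components of $\partial P^+(k)$. For $m>n$, every 1-cycle in $F_i(n)$ bounds in $\Int C^{m}$, and hence has linking number zero in $Z_+$ with every 1-cycle in $F_i(m)$.

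Proposition~\ref{prop:Haken} now gives a 2-sphere $S\subset\Int P^+(k)\subset \Int P^+$ separating $C_1$ from $C_2$ in $Z_+$. Let $\Delta\subset Z_+$ be the 3-ball bounded by $S$ that contains $C_1$. Identify $f^{-1}([1,2])$ with $Z_+\times[1,2]$ by the flow. Push $\Int\Delta$ upward along the flow into $\Delta\times(1,3/2)$, and call the resulting 3-ball $D_0$. A thin tubular neighborhood $h$ of $D_0$ in $\{f\geq1\}$ is a 3-handle attached to $U$ along $S$.

\smallskip
\textit{Step 2: killing the first homology.}
The sphere $S$ cuts $P^+$ into two pieces $J\supset F_2$ and $J'\supset F_1$, where $J$ misses $\Int\Delta$. By \eqref{eq:chain},
\[
H_1(\partial U)=H_1(L^-\cup J)\oplus H_1(J'\cup P^-\cup L^+),
\]
and both summands are free by Lemma~\ref{lem:U}. The first homology of a compact codimension zero submanifold of $S^3$ is generated by curves on its boundary. Applying this fact to $L^-$, $J'$ and $L^+$, we see that $H_1(J)$ maps onto the first summand and $H_1(P^-)$ maps onto the second. Choose embedded wedges of circles $\Lambda_+\subset\Int J-h$ and $\Lambda_-\subset\Int P^-$ whose circles form bases of the two summands. (A wedge of no circles is a point.) Let $\nu\Lambda_\pm$ be thin regular neighborhoods in $Z_\pm$, and put
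\[
Q_+=\{f\geq2\}\cup(\nu\Lambda_+\times[1,2]),\qquad
Q_-=\{f\leq-2\}\cup(\nu\Lambda_-\times[-2,-1]).
\]
These sets are contractible by Lemma~\ref{lem:level}. They are disjoint from each other and from $h$, and $Q_\pm\cap U=\nu\Lambda_\pm$. The circles of $\Lambda_+\cup\Lambda_-$ form a basis of $H_1(U)$, so Lemma~\ref{lem:U} and the Mayer--Vietoris sequence show that $U\cup Q_+\cup Q_-$ is acyclic. Therefore the submanifold
\[
V=U\cup Q_+\cup Q_-\cup h
\]
has the homology of $S^3$. In particular it is orientable. By duality, $\partial V$ consists of two homology spheres, each of which represents a generator of $H_3(V)$. Thus $V$ is a homology cobordism. A generator of $H_3(V)$ is also represented by a cycle $z$ which is the sum of $D_0$ and a 3-chain in $U$.

\smallskip
\textit{Step 3: the required properties.}
Take one trajectory through $\Int C_1$ and one through $\Int C_2$. Together with $m_\pm$ they form a loop in $X$ which misses $U$ and meets $D_0$ transversally once. Hence $z$ is nonzero in $H_3(X;\F)$, and the components of $\partial V$ are cross-sections.

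Let $\delta$ be the cocore of $h$. This arc is properly embedded in $V$, misses $U$, and meets $z$ transversally once. So it is nonzero in $H_1(V,\partial V;\F)$. Since $H_1(V;\F)=0$, it joins the two components of $\partial V$. Finally, flow $S$ down from level $1$ to level $\varepsilon$, and let
\[
D=D_0\cup(S\times[\varepsilon,1]).
\]
This is an embedded 3-ball, because $f$ has no critical value in $[\varepsilon,1]$. The added collar lies in $U(k)\subset U$. Hence $\partial D\subset\Int B$ by \eqref{eq:small}, and $\delta$ meets $D$ exactly once. As $B\subset U$, the arc $\delta$ misses $B$. Therefore $V$ is pinched.
\end{proof}

\section{Manolescu invariants of cross-sections}\label{sec:Floer}

In this section we show that the ends of a pinched cobordism are strongly restricted, and deduce Theorem~\ref{intro:thm:obstruction}.

\begin{theorem}\label{thm:abc}
If there is a pinched homology cobordism from $Y$ to $Y'$, then $\alpha(Y)=\beta(Y)=\gamma(Y)$.
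\end{theorem}

The geometric input is the following estimate.

\begin{proposition}\label{prop:rank}
If $V$ is a pinched homology cobordism from $Y$ to $Y'$, then the map $V_*\colon\mathcal{H}(Y)\to\mathcal{H}(Y')$ has rank at most one.
\end{proposition}

\begin{proof}
Let $B$, $D$, $\delta$ be as in Definition~\ref{def:pinched}, and put $K=\partial D$. Since $K\subset\Int B$, the group $H_1(V-K)\cong\Z$ is generated by a meridian. Let $\widetilde V$ be the double cover of $V$ branched along $K$. The projection identifies its boundary components with two copies of $Y$ and two copies of $Y'$. We describe $\widetilde V$ in two ways.

First, the cover is trivial over $V-\Int B$. Its two sheets give a decomposition
\[
\widetilde V\cong V\# V\#\Omega,
\]
where $\Omega$ is the double cover of $S^4=B\cup B^4$ branched along $K$. Order the incoming and the outgoing ends of $\widetilde V$ according to these two sheets. Since $\delta$ misses $B$, its lift starting on the first copy of $Y$ ends on the first copy of $Y'$.

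Second, let $B'$ be a 4-ball which is a regular neighborhood of $D$. The sphere $K$ is unknotted in $B'$, so the two sheets over $V-\Int B'$ give a decomposition
\[
\widetilde V\cong V\# V.
\]
Take an arc $\delta'\subset V-B'$ with the same endpoints as $\delta$. The loop $\delta\cup\delta'$ meets $D$ once, so it has odd linking number with $K$. Hence the lift of $\delta'$ starting on the first copy of $Y$ ends on the \textit{second} copy of $Y'$. In other words, the second decomposition identifies $\widetilde V$ with $V\#V$ with its outgoing ends interchanged.

Comparing the two descriptions, we see that $H_1(\Omega)=H_2(\Omega)=0$. Theorem~\ref{thm:sum} now gives
\[
\tau\circ(V_*\otimes V_*)=\widetilde V_*=c\,(V_*\otimes V_*),
\]
where $\tau$ interchanges the factors of $\mathcal{H}(Y')\otimes\mathcal{H}(Y')$ and $c=\Omega_*\in\F$. So $y\otimes x=c\,x\otimes y$ for all $x,y$ in the image of $V_*$. This is impossible if $x$ and $y$ are linearly independent.
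\end{proof}

To pass to equivariant cohomology, we take the stable image of a self-map of $\SWF(Y)$. A similar device appears in the connected Heegaard Floer homology of Hendricks, Hom and Lidman \cite{HHL}.

\begin{proof}[Proof of Theorem~\ref{thm:abc}]
All cohomology in this proof has coefficients in $\F$. Let $V$ be the pinched cobordism, and regard $-V$ as a cobordism from $Y'$ to $Y$. After suspension, $\Psi_{-V}\circ\Psi_V$ is represented by a $G$-map $g\colon I\to I$, where $I$ is a finite pointed $G$-complex of which $\SWF(Y)$ is a formal desuspension. By Theorem~\ref{thm:Pin2}(2), $g^*$ is an automorphism of $v^{-1}\widetilde H^*_G(I)$. By Proposition~\ref{prop:rank}, $g^*$ has rank at most one on $\widetilde H^*(I)$.

The module $\widetilde H^*_G(I)$ is finite dimensional in each degree. It is therefore a direct sum $\mathcal{A}\oplus \mathcal{N}$ of graded $\mathcal{R}$-modules, where $g^*$ is bijective on $\mathcal{A}$ and nilpotent in each degree on $\mathcal{N}$. The summand $\mathcal{N}$ dies in the localization. So $\mathcal{I}(Y)$ is a quotient of $\mathcal{A}$, up to a shift of degree.

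Let $I_\infty$ be the mapping telescope of $I\xrightarrow{g}I\xrightarrow{g}\cdots$. The $\varprojlim^1$ terms in the Milnor sequences vanish by finite dimensionality. Hence
\[
\widetilde H^*_G(I_\infty)\cong \mathcal{A}\quad\text{and}\quad\dim\widetilde H^*(I_\infty)\leq1.
\]
The Serre spectral sequence $H^*(BG;\widetilde H^*(I_\infty))\Rightarrow\widetilde H^*_G(I_\infty)$ has at most one nonzero row, and its coefficient system is trivial. So $\mathcal{A}$ is zero or a free $\mathcal{R}$-module of rank one.

It follows that $\mathcal{I}(Y)$ is generated by one homogeneous element. This element generates the localization over $v^{-1}\mathcal{R}$, so it equals $v^ke$ for some $k$. The definition of the invariants now gives $\alpha(Y)=\beta(Y)=\gamma(Y)$.
\end{proof}

We next record two properties of cross-sections. The first is the special case of the Cappell--Shaneson invariant \cite{CS} that we need. The inequality \eqref{eq:Lin} used for the second was proved by Lin \cite{L} in $\mathrm{Pin}(2)$-monopole Floer homology. We include proofs of both.

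\begin{lemma}\label{lem:cross}
Let $X$ be a closed connected nonorientable 4-manifold with $H_1(X)\cong\Z$, $H_2(X)\cong\Z^2$ and $w_2(X)=0$.\\
$(1)$ All cross-sections of $X$ have the same Rokhlin invariant.\\
$(2)$ Every cross-section $Y$ satisfies $-\alpha(Y)\leq\beta(Y)\leq-\gamma(Y)$.
\end{lemma}

\begin{proof}
Let $W_Y$ be the connected manifold obtained by cutting $X$ along a cross-section $Y$. The Mayer--Vietoris sequence gives $H_1(W_Y)=0$ and $H_2(W_Y)\cong\Z^2$. So $W_Y$ is orientable and spin. Its intersection form is even and unimodular of rank two, whence $\sigma(W_Y)=0$ and $b_2^+(W_Y)=1$. Since $X$ is nonorientable, we can orient $W_Y$ as a cobordism from $Y$ to $-Y$.

(1) The infinite cyclic cover of $X$ is orientable and spin, and a generator $t$ of the deck group reverses its orientation. Given two cross-sections $Y$ and $Y'$, choose lifts $\widetilde Y$ and $\widetilde Y'$, with $\widetilde Y'$ far from $\widetilde Y$ in the direction of $t$. They cobound a compact spin manifold $M$. The region between $\widetilde Y$ and $t\widetilde Y'$ is the union of $M$ and a copy of $\pm W_{Y'}$. It is also the union of a copy of $\pm W_Y$ and $tM$. Novikov additivity gives
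\[
\sigma(M)=\sigma(tM)=-\sigma(M).
\]
Thus $\sigma(M)=0$, and $\mu(Y)=\mu(Y')$.

(2) Let $W\colon Y\to Y'$ be any cobordism as in Theorem~\ref{thm:Pin2}(2) with $b_2^+(W)=1$. Then $\Psi_W$ induces a map $\mathcal{I}(Y')\to\mathcal{I}(Y)$ raising degrees by one. The Euler class of $\widetilde{\R}$ is $q$, so this map sends an element of the form $v^ke$ to one of the form $qv^{l}e$. Therefore
\begin{equation}\label{eq:Lin}
\beta(Y)\leq\alpha(Y').
\end{equation}
Apply this to $W_Y\colon Y\to-Y$ and to $-W_Y\colon -Y\to Y$. By Theorem~\ref{thm:Pin2}(1), we obtain $\beta(Y)\leq-\gamma(Y)$ and $-\beta(Y)\leq\alpha(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:thm:obstruction}]
Suppose that $\Crit(X)\leq3$. By Theorems~\ref{thm:pinch} and \ref{thm:abc}, $X$ has a cross-section $Y$ with $\alpha(Y)=\beta(Y)=\gamma(Y)$. Lemma~\ref{lem:cross}(2) forces $\beta(Y)=0$, and so $\mu(Y)=0$. By Lemma~\ref{lem:cross}(1), every cross-section has Rokhlin invariant zero, contrary to the hypothesis.
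\end{proof}

\section{Examples}\label{sec:example}

In this section we describe the two smooth structures and prove Theorem~\ref{intro:thm:main}.

\subsection{The standard structure}\label{subsec:standard}
We use the following result of Takens (\cite[Section~2]{T}; see also \cite[Chapter~7]{CLOT}). If a level set of a Morse function on a closed manifold of dimension at least two is connected, then the function can be changed near this level so that it has at most one critical point there.

In $S^3=\partial B^4$, take an equatorial 2-sphere, a pair of points lying on opposite sides of it, and a Hopf link in a small ball missing both. Attach a 3-handle along the sphere, a nonorientable 1-handle along the pair of points, and two 0-framed 2-handles along the link. The 3-handle turns $B^4$ into $S^3\times[0,1]$, and the 1-handle joins its two ends. So the result is $X_0$ with an open 4-ball removed.

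The four attaching spheres are disjoint. Hence $X_0$ has a Morse function with one minimum, one maximum, and four further critical points on a single level. This level is a quotient of $S^3$, so it is connected. Takens's result gives $\Crit(X_0)\leq3$.

\subsection{The exotic structure}\label{subsec:exotic}
The following is a version of the constructions in \cite{A2} and \cite{FS}. Let $\kappa$ be the figure-eight knot, and let $Y=S^3_{+1}(\kappa)$. Up to orientation this is the Brieskorn sphere $\Sigma(2,3,7)$, and $\mu(Y)=\operatorname{Arf}(\kappa)=1$.

Attach two 2-handles to $Y\times[0,1]$ along two unlinked meridians of $\kappa$, each with framing $+1$ in the surgery diagram. Call the resulting cobordism $W$. Blowing down the two meridians shows that its outgoing end is $S^3_{-1}(\kappa)$. This is $-Y$, since $\kappa$ is amphichiral. A meridian normally generates $\pi_1(Y)$, so $W$ is simply connected. Let $u_0$ be the class of $\kappa$, and $u_1,u_2$ the classes of the meridians, in the trace of the three-component framed link. Then $u_1-u_0$ and $u_2-u_0$ form a basis of $H_2(W)$. Both have square $0$, and their product is $-1$. Thus $W$ has the intersection form of $S^2\times S^2$.

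Let $X_1$ be the closed manifold obtained by identifying the two copies of $Y$ in $\partial W$. It is nonorientable, with $\pi_1(X_1)\cong\Z$ and $H_2(X_1)\cong\Z^2$. The map $H_2(W;\F)\to H_2(X_1;\F)$ is onto and $W$ is spin, so $w_2(X_1)=0$. By construction $Y$ is a cross-section of $X_1$.

We check that $X_1$ is homeomorphic to $X_0$; this also follows from Wang's classification \cite{W}. By Freedman's theorem \cite{F}, $-Y$ bounds a contractible topological 4-manifold $\Gamma$. Remove from $W$ a tubular neighborhood of an arc joining its ends. The result is simply connected, its boundary is the homology sphere $-(Y\# Y)$, and its form is that of $S^2\times S^2$. A compact simply connected topological 4-manifold with a given homology sphere boundary and an even form is determined by that form up to homeomorphism relative to the boundary (\cite{F}, \cite{B}). So this manifold is homeomorphic to $(\Gamma\natural\Gamma)\#(S^2\times S^2)$ relative to the boundary. Restoring the neighborhood of the arc, we find that $W$ is homeomorphic to $\Gamma\#\Gamma\#(S^2\times S^2)$ relative to the boundary. Hence $X_1$ is homeomorphic to
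\[
(\Gamma\cup_Y\Gamma)\#(S^1\ttimes S^3)\#(S^2\times S^2).
\]
The first summand is a homotopy 4-sphere, and so is homeomorphic to $S^4$ by \cite{F}.

\subsection{Proof of Theorem~\ref{intro:thm:main}}
By Subsection~\ref{subsec:standard} and the first assertion of Theorem~\ref{thm:pinch}, we have $\Crit(X_0)=3$. By Subsection~\ref{subsec:exotic}, the manifold $X_1$ is homeomorphic to $X_0$ and satisfies the hypotheses of Theorem~\ref{intro:thm:obstruction}. Therefore $\Crit(X_1)\geq4$. \qed

\end{document}
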